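# Double Hurwitz numbers, quiver moduli and high genus asymptotics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an ELSV-type formula for all connected double Hurwitz numbers. The integral is taken over a smooth projective moduli space of quiver representations that depends only on the chamber of polynomiality, and wall-crossing is induced by birational modifications of this space. This answers a question of Bertram, Cavalieri and Markwig. Equivalently, the all-genus Hurwitz series is an explicit multiple of the probability that a random bipartite graph satisfies a weighted Hall condition. We then determine, uniformly in the degree, the large genus asymptotics of all double Hurwitz numbers with $o(\sqrt g)$ parts and of the classical connected Hurwitz numbers. The latter result includes the regime of genus proportional to degree, posed as a problem by Chapuy, Louf and Walsh.

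## 1. Introduction

Let $\lambda=(\lambda_1,\dots,\lambda_m)$ and $\mu=(\mu_1,\dots,\mu_n)$ be partitions of $d$. Put $\ell=m+n$ and $r=2g-2+\ell$. The double Hurwitz number $H_g(\lambda,\mu)$ counts connected genus $g$ covers of $\mathbb P^1$ with profiles $\lambda,\mu$ over $0,\infty$ and with $r$ further fixed simple branch points. The preimages of $0$ and $\infty$ are labelled, and each cover has weight $1/|\mathrm{Aut}|$. Write
$$\mathsf H_{\lambda,\mu}(z)=\sum_{g\ge0}H_g(\lambda,\mu)\frac{z^r}{r!},\qquad \varsigma(z)=2\sinh\frac z2,\qquad \mathcal S(z)=\frac{\varsigma(z)}z .$$

### Previous results

**Geometry.** Double Hurwitz numbers are polynomial on the chambers of the resonance arrangement and satisfy wall-crossing formulas [GJV, SSV, CJM, J]. Goulden, Jackson and Vakil [GJV] proposed that an analogue of the ELSV formula should explain the polynomiality.

Intersection formulas are known in terms of Chiodo classes [BDKLM, DL] and double ramification cycles [CM, CMR]. They are built from spaces or cycles that vary with the parts themselves. Borot, Do, Karev, Lewański and Moskovsky [BDKLM] remark that a better formula than theirs should exist. Bertram, Cavalieri and Markwig [BCM] ask:

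> "can double Hurwitz numbers be obtained as intersections of tautological classes on some family of birational moduli spaces — constant in the polynomiality chambers — in a way that naturally explains the structure of the polynomials? Can the wall crossings be somehow seen as coming from the birational transformations occurring when crossing the walls?"

**Asymptotics.** Asymptotics are known for fixed genus or fixed degree; see [DYZ, DHR, Li]. When both grow, Louf and Teyssier [LT] proved that the fixed-degree asymptotics persist as long as $2g/d-\log d\to\infty$. When $r$ is proportional to $d$, Chapuy, Louf and Walsh [CLW] estimated the *disconnected* classical numbers up to a factor $e^{o(d)}$. They posed the connected case, even to that precision, as an open problem.

### New results

Let $V$ be the disjoint union of $m$ *rows* and $n$ *columns*. For $A\subset V$, let $\lambda_A$ and $\mu_A$ be the sums of the parts indexed by the rows and by the columns of $A$.

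A *stability parameter* is a vector $\theta\in\mathbb R^V$ with $\theta(V)=0$, where $\theta(A)=\sum_{v\in A}\theta_v$. It is *generic* if $\theta(A)\neq0$ for all nonempty proper $A$. It is *adapted* to $(\lambda,\mu)$ if it is generic and $\theta(A)$ has the sign of $\lambda_A-\mu_A$ whenever the latter is nonzero. Thus $\theta$ lies in a chamber of the resonance arrangement whose closure contains $(\lambda,-\mu)$.

A *graph* is a set $G\subset[m]\times[n]$ of arrows from rows to columns. A set of vertices is *closed* if no arrow leaves it. The graph is *$\theta$-stable* if $\theta(A)<0$ for every nonempty proper closed $A$. This is a weighted form of Hall's marriage condition.

Let $X_\theta$ be the quotient of the set of complex $m\times n$ matrices with $\theta$-stable support by rescaling of rows and columns. This is King's moduli space of representations of the complete bipartite quiver with dimension vector $(1,\dots,1)$. For adapted $\theta$ it is a smooth projective toric variety of dimension $(m-1)(n-1)$. It depends only on the chamber of $\theta$. The $(i,j)$ entry of the matrix is a section of a tautological line bundle $L_{ij}$. Put $D_{ij}=c_1(L_{ij})$.

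For $z>0$, let $\mathbf G$ be the random graph containing each arrow $(i,j)$ independently with probability $1-e^{-z\lambda_i\mu_j}$. Let $P_\theta$ be the probability that $\mathbf G$ is $\theta$-stable.

**Theorem 1.** *For all $\lambda,\mu$ and every adapted $\theta$,*
$$\varsigma(dz)\prod_i\lambda_i\prod_j\mu_j\cdot\mathsf H_{\lambda,\mu}(z)\;=\;\int_{X_\theta}\prod_{i,j}\frac{\varsigma(z\lambda_i\mu_j+D_{ij})}{\mathcal S(D_{ij})}\;=\;e^{zd^2/2}\,P_\theta .\tag{1}$$

The formula covers all genera at once and holds on the walls as well. Section 3 derives from it the polynomiality, the degrees, the parity and the wall-crossing, which answers both questions of [BCM]. The lowest order term in $z$ is a sum over stable spanning trees. A positive tree formula in genus zero was found earlier by Duchi, Poulalhon and Schaeffer [DPS].

**Theorem 2.** *Put $t=2r/(d-1)$. As $\ell^2/g\to0$, uniformly in $d\ge2$ and in the parts,*
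$$H_g(\lambda,\mu)\sim\frac{2\binom d2^r}{1-e^{-t}}\prod_i\frac{1-e^{-t\lambda_i}}{\lambda_i}\prod_j\frac{1-e^{-t\mu_j}}{\mu_j}.$$

Let $h_{g,d}=H_g(1^d,1^d)/d!^2$ be Hurwitz's number of connected, simply branched covers. Here $r=2g-2+2d$. The function
$$\rho(t)=\tfrac t2\coth\tfrac t2+\mathcal S(t)^{-2}$$
is an increasing bijection from $(0,\infty)$ to $(2,\infty)$.

**Theorem 3.** *Define $t$ by $\rho(t)=r/(d-1)$. As $g\to\infty$, uniformly in $d\ge2$,*
$$h_{g,d}\sim\frac{2\,r!}{d!^2}\Big(\frac dt\Big)^{r}\,\varsigma(t)^{2d-1}\,e^{-\frac{dt}2\coth\frac t2}\sqrt{\frac{1-\mathcal S(t)^{-2}}{2\pi(d-1)\,t\rho'(t)}} .$$

No relation between $g$ and $d$ is assumed. In particular, this solves the problem of [CLW], with an asymptotic equivalent in place of an exponential estimate. As an illustration, $h_{2,3}=364$ and the formula gives about $369$.

**Scope.** The spaces $X_\theta$ are not compactified Picard varieties, and we do not prove the conjecture of [GJV] in its Picard form. Read literally, that form cannot hold with an irreducible compactification and its ordinary fundamental class. In genus one with one marked point it requires $\int\psi^2=1/24$ on a proper surface. But $\psi$ has degree zero on the complete fibres of $\mathrm{Pic}_{1,1}\to\mathcal M_{1,1}$, so the Hodge index theorem gives $\int\psi^2\le0$.

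## 2. Proof of Theorem 1

We use the standard operators $\mathcal E_a(w)$ on the infinite wedge [O, OP]; see also [BDKLM, §3]. They have the following properties.

* They satisfy $[\mathcal E_a(w),\mathcal E_b(w')]=\varsigma(aw'-bw)\,\mathcal E_{a+b}(w+w')$.
* The operator $\mathcal E_a(w)$ kills the vacuum if $a>0$ and the covacuum if $a<0$. The operator $\mathcal E_0(w)$ multiplies both by $1/\varsigma(w)$.
* Hurwitz series are connected vacuum expectations:
$$\prod_i\lambda_i\prod_j\mu_j\cdot \mathsf H_{\lambda,\mu}(z)=\Big\langle\prod_i\mathcal E_{\lambda_i}(0)\prod_j\mathcal E_{-\mu_j}(z\mu_j)\Big\rangle^{\circ}.\tag{2}$$

Step 1 below is a Harder–Narasimhan factorization in the style of Reineke [R] and Kontsevich–Soibelman [KS]. For bipartite quivers such factorizations also govern the tropical vertex [RW]. The new step is to evaluate one in the infinite wedge.

**Step 1: a factorization.** Fix $z>0$ and put $\langle A,B\rangle=\lambda_A\mu_B-\lambda_B\mu_A$. Let $\mathfrak g$ be the nilpotent associative algebra with basis $e_A$, for $\emptyset\ne A\subset V$, and product
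$$e_Ae_B=e^{z\langle A,B\rangle/2}\,e_{A\cup B}\quad\text{if }A\cap B=\emptyset,\qquad e_Ae_B=0\quad\text{otherwise}.$$
For disjoint sets we have $[e_A,e_B]=\varsigma(z\langle A,B\rangle)e_{A\cup B}$. Let $\mathfrak g_\pm$ be the subalgebra spanned by the $e_A$ with $\pm\theta(A)>0$.

Put $f_A=e^{z\lambda_A\mu_A/2}e_A$ and $f_\emptyset=1$. For disjoint $A,B$,
$$f_Af_B=e^{-z\lambda_B\mu_A}f_{A\cup B}.\tag{3}$$
The coefficient is the probability that $\mathbf G$ has no arrow from $B$ to $A$. By (3),
$$\gamma:=\exp\Big(\sum_{\text{rows }i}e_{\{i\}}\Big)\exp\Big(\sum_{\text{columns }j}e_{\{j\}}\Big)=\sum_{A\subset V}f_A .$$

Call a graph on a vertex set $B$ *positive* if $\theta(F)<\theta(B)$ for every closed $F\subsetneq B$. Call it *negative* if $\theta(F)\le0$ for every closed $F\subset B$.

We claim that a graph on any vertex set has a unique closed set $B$ such that the graph induced on $B$ is positive and the graph induced on the complement is negative. For existence, take a closed set that maximizes $\theta$ and is minimal among maximizers. For uniqueness, let $B$ be any such set and let $F$ be closed. Then
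$$\theta(F)=\theta(F\cap B)+\theta(F\setminus B)\le\theta(B),$$
with equality only if $F\supset B$. So $B$ is the smallest maximizer.

Let $P_+(A)$ and $P_-(A)$ be the probabilities that the graph induced by $\mathbf G$ on $A$ is positive and negative, respectively. The claim, independence and (3) give
$$\gamma=\Big(\sum_AP_-(A)f_A\Big)\Big(\sum_BP_+(B)f_B\Big).$$
If $P_+(B)\neq0$, then $B=\emptyset$ or $\theta(B)>0$. If $P_-(A)\ne0$, then $A\in\{\emptyset,V\}$ or $\theta(A)<0$. Also $P_-(V)=P_\theta$ and $\mathfrak g f_V=0$. Hence
$$\gamma=\exp(a_-)\exp(P_\theta f_V)\exp(a_+)\qquad\text{with }a_\pm\in\mathfrak g_\pm.\tag{4}$$

**Step 2: the infinite wedge.** Introduce commuting variables $y_v$ with $y_v^2=0$, and put $y_A=\prod_{v\in A}y_v$. By the commutation relation,
$$e_A\longmapsto y_A\,\mathcal E_A,\qquad \mathcal E_A:=\mathcal E_{\lambda_A-\mu_A}(z\mu_A),$$
is a homomorphism of Lie algebras. The undefined operator $\mathcal E_0(0)$ never occurs. By the Baker–Campbell–Hausdorff formula, which is finite here, (4) holds for the corresponding operators.

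Take vacuum expectations, then logarithms, then the coefficient of $y_V$. The left side gives (2).

On the right side, $\theta(A)>0$ implies $\lambda_A\ge\mu_A$. So $a_+$ multiplies the vacuum by a linear combination of monomials $y_A$ with $A\neq V$. The same holds for $a_-$ and the covacuum. Only the middle factor therefore contributes to the coefficient of $y_V$ in the logarithm, and it contributes $e^{zd^2/2}P_\theta/\varsigma(dz)$. This proves that the outer terms of (1) are equal.

**Step 3: Riemann–Roch.** For an acyclic quiver and generic $\theta$, the moduli space of stable representations of dimension $(1,\dots,1)$ is either empty or a smooth projective toric variety [K, Hi]. In the second case $\chi(\mathcal O)=1$.

Given a graph $G$, the matrix entries outside $G$ vanish transversally on $X_\theta$. They cut out the moduli space of the quiver $G$, which is nonempty exactly when $G$ is stable. The Koszul complex gives
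$$\chi\Big(X_\theta,\prod_{(i,j)\notin G}(1-L_{ij}^{-1})\Big)=\mathbf 1_{G\text{ stable}}.$$
Averaging over $\mathbf G$,
$$P_\theta=\chi\Big(X_\theta,\prod_{i,j}\big(1-e^{-z\lambda_i\mu_j}L_{ij}^{-1}\big)\Big).$$
The Euler sequence $0\to\mathcal O^{\ell-1}\to\bigoplus L_{ij}\to TX_\theta\to0$ shows that the Todd class is $\prod D_{ij}/(1-e^{-D_{ij}})$. Hirzebruch–Riemann–Roch and $\sum\lambda_i\mu_j=d^2$ now give the second equality of (1). ∎

## 3. Wall-crossing, polynomiality and Betti numbers

Let $\Phi_\theta$ be the integral in (1). Step 3 shows that $\Phi_\theta=e^{z\lambda_V\mu_V/2}P_\theta$ for every generic $\theta$ and arbitrary values of the parts. The same holds with $V$ replaced by a subset.

**Wall-crossing.** Write $V=A\sqcup B$. Let $\theta^0$ lie on the wall $\theta(A)=0$ and on no other wall. Let $\theta^\pm$ be nearby generic parameters with $\pm\theta^\pm(A)>0$.

A graph is $\theta^+$-stable if and only if all closed sets have $\theta^0\le0$ and $A$ is not closed. The same holds for $\theta^-$ and $B$. When $A$ or $B$ is closed, all closed sets have $\theta^0\le0$ exactly when the graphs induced on $A$ and on $B$ are $\theta^0$-stable.

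Thus the graphs that are stable for $\theta^+$ only are those that are stable on $A$ and on $B$, have no arrow from $B$ to $A$, and have some arrow from $A$ to $B$. The corresponding locus in $X_{\theta^+}$ is a projective bundle over $X_{\theta^0|A}\times X_{\theta^0|B}$. Its fibre coordinates are the arrows from $A$ to $B$. Passing to $X_{\theta^-}$ replaces it with the projective bundle of arrows from $B$ to $A$.

Subtracting the probabilities of these two loci gives
$$P_{\theta^+}-P_{\theta^-}=\big(e^{-z\lambda_B\mu_A}-e^{-z\lambda_A\mu_B}\big)P_{\theta^0|A}P_{\theta^0|B}.$$
When $\lambda_V=\mu_V=d$ we have $\langle A,B\rangle=d(\lambda_A-\mu_A)$, so
$$\Phi_{\theta^+}-\Phi_{\theta^-}=\varsigma\big(zd(\lambda_A-\mu_A)\big)\,\Phi_{\theta^0|A}\,\Phi_{\theta^0|B}.\tag{5}$$

**Polynomiality.** Suppose $\ell\ge3$. The coefficient $[z^k]\Phi_\theta$ is a homogeneous polynomial of degree $2k$ in the parts. The integrand is a product of $mn$ odd series, and $\dim X_\theta=mn-\ell+1$. So this coefficient vanishes unless $k-(\ell-1)$ is even and nonnegative.

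Next, $\Phi_\theta$ is divisible by $d\prod\lambda_i\prod\mu_j$. Indeed, starting from a chamber where $X_\theta$ is empty, it is a sum of terms (5). If $|A|\ge2$, then $\Phi_{\theta^0|A}$ is divisible by the parts in $A$, because stable graphs have no isolated vertices. If $|A|=1$, the missing part is $\pm(\lambda_A-\mu_A)$. The same applies to $B$, and $A,B$ are not both singletons.

Expanding $1/\varsigma(dz)$ now shows that $H_g$ is polynomial on each closed chamber. Its homogeneous components have degrees $4g-3+\ell-2k$ with $0\le k\le g$. This is the structure predicted in [GJV] and proved algebraically in [J].

**Betti numbers.** Replace the arrow $(i,j)$ by $\lambda_i\mu_j$ parallel arrows, and let $Y_\theta$ be the resulting moduli space, of dimension $d^2-\ell+1$. If $q=e^z$ is a prime power, then $Y_\theta$ has $q^{d^2}P_\theta/(q-1)^{\ell-1}$ points over $\mathbb F_q$. Hence
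$$\Phi_\theta=\varsigma(z)^{\ell-1}\sum_kb_{2k}(Y_\theta)\,e^{z(k-\frac12\dim Y_\theta)}.$$
So the Betti numbers of one smooth projective variety determine $H_g(\lambda,\mu)$ for every $g$.

## 4. Extracting the genus

From now on $c$ and $C$ denote positive constants whose values may change.

**Lemma 4.** *The function $M(z)=\mathsf H_{\lambda,\mu}(z)/z^{\ell-2}$ satisfies $|M(ze^{i\phi})|\le M(z\cos\phi)$ for $z>0$.*

*Proof.* We run Johnson's commutation algorithm [J] on (2). For $k\geq 2$, the connected expectation $\langle\mathcal E_{A_1}\cdots\mathcal E_{A_k}\rangle^\circ$ vanishes if $\theta(A_1)<0$ or $\theta(A_k)>0$, since an outer operator then acts by a scalar. Otherwise some adjacent pair $A,B$ has $\theta(A)>0>\theta(B)$, which implies $\langle A,B\rangle\ge0$. Swap this pair and add the commutator term.

The process terminates. It writes (2) as a sum of terms
$$\varsigma(a_1z)\cdots\varsigma(a_{\ell-1}z)/\varsigma(dz),$$
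where the $a_j$ are nonnegative integers and the last one is a multiple of $d$. Both $\varsigma(az)/z$ and $\varsigma(kdz)/\varsigma(dz)$ are Laplace transforms of positive measures. Hence so is $M$, and the inequality follows. ∎

**Lemma 5.** *Consider a sequence of data $(\lambda,\mu,g,z,\nu)$ with $z>0$ and $\nu\to\infty$. Suppose that*

1. *$e^{-2gy/\sqrt\nu}\,M(ze^{y/\sqrt\nu})/M(z)\to e^{y^2/2}$ for each real $y$;*
2. *$M(ze^{-a})\le Ce^{-c\nu a}M(z)$ for $0\le a\le1$.*

*Then $H_g(\lambda,\mu)\sim 2\,r!\,z^{-r}\,\mathsf H_{\lambda,\mu}(z)/\sqrt{2\pi\nu}$.*

*Proof.* Let $\xi$ be the random even integer with $\mathbb E\,x^\xi=M(zx)/M(z)$. By the first hypothesis, $(\xi-2g)/\sqrt\nu$ converges to a standard Gaussian. We have
$$\mathbb P(\xi=2g)=\frac1\pi\int_{-\pi/2}^{\pi/2}\mathbb E\,e^{i\phi(\xi-2g)}\,d\phi .$$
Since $\cos\phi\le e^{-\phi^2/4}$ and $M$ is increasing, Lemma 4 and the second hypothesis bound the integrand by $Ce^{-c\nu\phi^2}$. Rescaling $\phi$ and applying dominated convergence gives $\mathbb P(\xi=2g)\sim2/\sqrt{2\pi\nu}$. ∎

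## 5. Proof of Theorem 2

Put $\omega=zd^2$, $a_i=\lambda_i/d$ and $b_j=\mu_j/d$. We can generate $\mathbf G$ as follows. Row $i$ throws a Poisson$(\omega a_i)$ number of balls, and each ball lands in column $j$ with probability $b_j$.

Let $E$ be the event that no row is isolated, and $F$ the event that no column is isolated. We claim that, as $\omega/\ell^2\to\infty$,
$$P_\theta\sim\mathbb P(E)\,\mathbb P(F)=\prod_i(1-e^{-\omega a_i})\prod_j(1-e^{-\omega b_j}).\tag{6}$$

**Upper bound.** Stability implies both $E$ and $F$. A Poisson variable conditioned to be positive is stochastically at most one plus an unconditioned copy. So conditioning on $E$ is dominated by throwing $m$ extra balls. Their occupancy numbers are multinomial, hence negatively associated [JP]. Therefore
$$\mathbb P(F\mid E)\le\prod_j\big(1-e^{-\omega b_j}(1-b_j)^m\big)\le\mathbb P(F)\,(1+m/\omega)^n .$$

**Lower bound.** An unstable graph has a nonempty proper closed set $A$ with $\lambda_A\ge\mu_A$. Take the rows inside $A$ and the columns outside $A$. This shows:

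$(*)$ *In an unstable graph there are nonempty sets $I$ of rows and $J$ of columns, with no arrow between them, such that $a_I+b_J\ge1$.*

Let $E'\subset E$ be the event that every nonempty set $I$ of rows has a neighbourhood of $b$-weight greater than $\min(a_I,\frac12)$. Define $F'$ symmetrically. In $(*)$, the event $E'$ fails if $b_J\ge\frac12$, and $F'$ fails otherwise. Both events are increasing, so Harris's inequality gives $P_\theta\ge\mathbb P(E')\mathbb P(F')$. By symmetry it suffices to show that $\mathbb P(E'\mid E)\to1$.

Suppose $|I|=k$ and $b_J\le\frac12$. Given $E$, all neighbours of $I$ lie in $J$ with probability
$$\prod_{i\in I}\frac{e^{\omega a_ib_J}-1}{e^{\omega a_i}-1}\le b_J^{\,k}\,e^{-\omega a_I/4}.$$
Suppose $a_I\le1/(2n)$ and $I$ violates $E'$. Then all its neighbours lie in $\{j:b_j\le a_I\}$, a set of weight at most $na_I$. This has conditional probability at most
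$$(na_I)^ke^{-\omega a_I/4}\le\big(4nk/(e\omega)\big)^k.$$
For the remaining $I$, take a union bound over all pairs $(I,J)$. Since $\binom mk\le(em/k)^k$,
$$1-\mathbb P(E'\mid E)\le\sum_{k\ge1}(4mn/\omega)^k+2^\ell e^{-\omega/(8n)}\longrightarrow0 .$$
This proves (6).

By Theorem 1, we obtain $\mathsf H_{\lambda,\mu}(z)\sim e^{z\binom d2}f(z)$, where
$$f(z)=\frac1{1-e^{-dz}}\prod_i\frac{1-e^{-dz\lambda_i}}{\lambda_i}\prod_j\frac{1-e^{-dz\mu_j}}{\mu_j},\qquad |zf'/f|\le\ell .$$
Take $z=r/\binom d2$, so that $\omega\ge2r$ and $dz=t$. Uniformly for $|a|\le1$,
$$M(ze^a)/M(z)=(1+o(1))\exp\big(r(e^a-1)+O(\ell|a|)\big).$$
Since $\ell=o(\sqrt r)$, Lemma 5 applies with $\nu=r$. Stirling's formula finishes the proof. ∎

## 6. Proof of Theorem 3

Now $\lambda=\mu=1^d$, and we write $P_d$ for $P_\theta$. Define
$$s=\mathcal S^2,\qquad\eta=1-\frac1s,\qquad\sigma=\log s+\frac1s,\qquad\varphi(t)=\log s(t)+2-\tfrac t2\coth\tfrac t2 .$$
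Differentiation gives
$$(t\varphi)'=\sigma,\qquad t\varphi'=\rho-2,\qquad\sigma'=\eta\,s'/s .$$
The function $s'/s=\coth\frac t2-\frac2t$ increases from $0$ to $1$. So $\log s$ and $\sigma$ are increasing, convex and $1$-Lipschitz. Also $\rho(t)-2=\int_0^1xt\,\sigma'(xt)\,dx$, so $\rho'>0$.

Put $\kappa=\max(1,1/t)$. The expansions at $0$ and $\infty$ give
$$\eta\asymp\kappa^{-2},\qquad\sigma'\asymp\kappa^{-3},\qquad|\sigma''|\le C\kappa^{-2},\qquad\big|(\log(s-1))^{(j)}\big|\le C\kappa^j\quad(j=1,2).\tag{7}$$

**Proposition 6.** *Let $d\ge2$ and $t=dz$. As $dt^4\to\infty$,*
$$P_d\sim\sqrt{\eta(t)}\,\Big((1-e^{-t})^2\,e^{-t/(e^t-1)}\Big)^d.$$

*Proof of Theorem 3 from Proposition 6.* By Theorem 1,
$$M(z)\sim d^{2d-2}\,e^{(d-1)(\varphi(t)-2)}f(t),\qquad f=\sqrt\eta\,\varsigma\,e^{-\frac t2\coth\frac t2},$$
and $tf'/f$ is bounded. Choose $t$ as in Theorem 3, and put $\psi(a)=(d-1)\varphi(te^a)$. Then $\psi'(0)=2g$ and $\psi''(0)=(d-1)t\rho'(t)=:\nu$.

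The functions $\rho-2$ and $t\rho'$ are positive. They are asymptotic to positive multiples of $t^4$ at $0$ and of $t$ at $\infty$. Hence $g\asymp\nu\asymp d\min(t^4,t)$, so $dt^4\to\infty$. For the same reason, uniformly in $t$, we have $\psi''(a)/\nu\to1$ as $a\to0$, and $\psi'(a)\ge c\nu$ for $|a|\le1$. Both hypotheses of Lemma 5 follow, and its conclusion is Theorem 3. ∎

To prove Proposition 6, we divide by an approximate solution of a quadratic recursion and read the result as a Markov chain. This idea was used for linear recursions in [EFLW]. Here the jump probabilities involve the unknown numbers themselves, and the normalization comes from large $d$, through Theorem 1.

### 6.1 The dense case

Suppose $t\ge d^{1/3}$. Then $t\to\infty$, and the right side of Proposition 6 tends to $1$. In $(*)$ we may shrink $I$ and $J$ so that $|I|+|J|=d$. Hence
$$1-P_d\le\sum_{a=1}^{d-1}\binom da^2e^{-za(d-a)}\le2\sum_{a\ge1}(d^2e^{-t/2})^a\to0 .$$

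We may therefore assume $t<d^{1/3}$. Put $N=z^{-4/5}$ and $n_1=\lceil z^{-3/2}\rceil$. Then
$$z\to0,\qquad d/N\to\infty,\qquad d\le n_1.$$

From now on $n$ is a variable degree, and $t=nz$ with the same $z$. Put
$$u_n=\frac{n^2\,\mathsf H_{1^n,1^n}(z)}{n!^2\,z^{2n-2}},\qquad\tilde u_n=\frac z{2\pi}\frac{\sqrt{s(t)-1}}{s(t)}\,e^{n\varphi(t)},\qquad R_n=\frac{u_n}{\tilde u_n}.$$
By Theorem 1 and Stirling's formula, the ratio of the two sides of Proposition 6 in degree $n$ is $R_n(1+O(1/n))$. The dense case gives $R_{n_1}\to1$. It remains to prove $R_d-R_{n_1}\to0$.

### 6.2 An a priori bound

The Toda equation [O, P] states that
$$\sum_ku_kx^k=x\exp\Big(\sum_ks(kz)\,u_kx^k\Big).\tag{8}$$
Therefore
$$u_k=\frac1{k!}\sum_T\prod_{v\ne\text{root}}s(z|T_v|),$$
where $T$ runs over rooted labelled trees on $k$ vertices and $T_v$ is the subtree rooted at $v$. At $z=0$ this equals $u_k^0=k^{k-1}/k!\le k^{-3/2}e^k$. We claim that
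$$0\le u_k-u_k^0\le z^2k\big(1+k\eta(kz)^2\big)e^{k\sigma(kz)}.\tag{9}$$

Write $s=s(kz)$. Convexity of $\log s$ gives $s(z|T_v|)\le s^{|T_v|/k}$. Also $\sum_{v\neq\text{root}}|T_v|=\sum_v\mathrm{depth}(v)$. By the inequality of arithmetic and geometric means, the weight of $T$ is at most $\frac1k\sum_vs^{\mathrm{depth}(v)}$.

There are $k!\,j\,k^{k-j-1}/(k-j)!$ pairs $(T,v)$ with $v$ at depth $j-1$. Since $s^{j-1}-1\le js^j\log s$,
$$u_k-u_k^0\le\frac{\log s}{k^2}\sum_{j=1}^kj^2s^j\frac{k^{k-j}}{(k-j)!}\le\frac{\log s}{k^2}\,e^{k\sigma(kz)}\,\mathbb E\big(k-\mathrm{Poisson}(k/s)\big)^2 .$$
The expectation equals $k^2\eta(kz)^2+k/s$, and $\log s\le k^2z^2/12$. This proves (9).

### 6.3 A nearly stochastic recursion

Logarithmic differentiation of (8) gives the recursion of [DYZ]:
$$(n-1)u_n=\sum_{k=1}^{n-1}k\,s(kz)\,u_ku_{n-k}.$$
Pair the terms $k$ and $n-k$ and divide by $\tilde u_n$. This yields $R_n=\sum_{k\le n/2}q_{n,k}R_{n-k}$, where
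$$q_{n,k}=s(t)\,u_k\,\beta_k\sqrt{\frac{s(t-kz)-1}{s(t)-1}}\;\exp\Big(-\int_0^k\sigma(t-xz)\,dx\Big),$$
$$\beta_k=\frac{n-k+k\,s(kz)/s(t-kz)}{n-1}\in[\tfrac12,2].$$
The term $k=n/2$ is halved, and we set $q_{n,k}=0$ for $k>n/2$.

Put $\Sigma_n=\sum_kq_{n,k}$ and $\delta=z\kappa^5=\max\big(z,(N/n)^5\big)$.

**Lemma 7.** *If $\delta$ is below a small absolute constant, then:*

* *(a) $q_{n,k}\le Ck^{-3/2}e^{-ck/\kappa^4}$.*
* *(b) $q_{n,1}\ge c$. If $t\le4$, then for each fixed $A$ we have $q_{n,k}\ge c_Ak^{-3/2}$ for $k\le\min(A\kappa^4,n/2)$.*
* *(c) $|\Sigma_n-1|\le Cz^2\kappa^8$.*

*Proof.* Put $y=k\kappa^{-4}$, so that $k/n\le kz\kappa=\delta y$. We first show that, for $k\le n/2$,
$$s(t)\exp\Big(k\sigma(kz)-\int_0^k\sigma(t-xz)\,dx\Big)\le Ce^{-cy}.\tag{10}$$
By convexity and (7), the exponent is at most $k(\sigma(t/2)-\sigma(3t/4))\le-ckt\kappa^{-3}$. Since $s(t)\le e^t$, this proves (10) if $t\le1$ or $k\ge2/c$. In the remaining case $k\sigma(kz)$ is bounded, and the integral is at least $\sigma(t-z)\ge\log s(t)-1$. So (10) holds there too.

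Let $q^0_{n,k}$ be $q_{n,k}$ with $u_k$ replaced by $u_k^0$. Note that $z^2k=\delta^2y^{5/2}k^{-3/2}$. Then (9) and (10) give
$$q^0_{n,k}\le Ck^{-3/2}e^{-cy},\qquad0\le q_{n,k}-q^0_{n,k}\le C\delta^2y^2k^{-3/2}e^{-cy}.\tag{11}$$
This proves (a).

From here on, $s,\eta,\sigma$ are evaluated at $t$. Consider the Borel distribution
$$p_k=s\,u_k^0e^{-k\sigma}=\frac{(k/s)^{k-1}e^{-k/s}}{k!}.$$
Its moments are
$$\sum p_k=1,\qquad\sum kp_k=\eta^{-1},\qquad\sum k^2p_k=\eta^{-3}.$$
Since $s\le e^\sigma$ and $\sigma-1\ge\eta^2/2$, we also have $p_k\le Ck^{-3/2}e^{-cy}$.

For $k<n/2$, write $q^0_{n,k}=p_ke^{\Delta_k}$. The first order part of $\Delta_k$ is
$$L_k=\frac{1-k\eta}{n-1}-\frac{kz\,s'}{2(s-1)}+\frac{k^2z\,\sigma'}2 .$$
Use Taylor's formula, the bounds (7), and the inequality $0\le s(kz)/s(t-kz)-1/s(t)\le2kz$. They give
$$|L_k|\le C\delta(y+y^2),\qquad|\Delta_k-L_k|\le C\delta^2(y^2+y^3).\tag{12}$$
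The same holds at $k=n/2$ before halving. So $q_{n,k}\ge c_Ap_k$ for $y\le A$ and $k\le n/2$. Part (b) follows from $p_1\ge1/e$, Stirling's formula and $\sigma-1=O(t^4)$.

Combining (11) and (12) with $|e^\Delta-1-\Delta|\le\Delta^2(1+e^\Delta)$ gives
$$|q_{n,k}-p_k(1+L_k)|\le C\delta^2y^2k^{-3/2}e^{-cy}.$$
This also holds for $k\ge n/2$, because then $\delta y\ge\frac12$ and each term on the left is separately this small. The sum of the right side over $k$ is $O(\delta^2\kappa^{-2})=O(z^2\kappa^8)$.

Finally, since $s-1=s\eta$ and $\sigma'=\eta s'/s$,
$$\sum_kp_kL_k=0-\frac{zs'}{2(s-1)\eta}+\frac{z\sigma'}{2\eta^3}=0 .$$
This proves (c). ∎

### 6.4 The accumulated error

Let $(Z_j)$ be the Markov chain that jumps from $n$ to $n-k$ with probability $q_{n,k}/\Sigma_n$. By Lemma 7, its mean jump is of order $\kappa^2$.

Fix $n_0\le n_1$ with $n_0/N$ large, and let $\tau$ be the first time the chain is at most $n_0$. Then $Z_\tau>n_0/2$ and
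$$R_n=\mathbb E_n\Big[R_{Z_\tau}\prod_{j<\tau}\Sigma_{Z_j}\Big].\tag{13}$$

The function $W(n)=(N/n)^5+z^2(n_1-n)$ is convex and satisfies $-W'(n)\ge z^2\kappa^6$. By Lemma 7(c), there is an absolute constant $K$ with
$$K\,\mathbb E_nW(Z_1)\ge KW(n)+|\Sigma_n-1| .$$
Put $\varepsilon=KW(n_0/2)$, which is $O((N/n_0)^5+z^{1/2})$, and suppose $\varepsilon\le\frac12$. For $n_0<n\le n_1$ we get
$$(1+|\Sigma_n-1|)\,\mathbb E_n[1-KW(Z_1)]\le1-KW(n).$$
Iterating gives $\mathbb E_n\prod_{j<\tau}(1+|\Sigma_{Z_j}-1|)\le(1-\varepsilon)^{-1}$. Hence
$$\mathbb E_n\Big|\prod_{j<\tau}\Sigma_{Z_j}-1\Big|\le2\varepsilon .\tag{14}$$

First take $n_0=\lceil BN\rceil$, with $B$ a large constant. For $n\asymp N$, (9) gives $u_n\le Cz^2ne^n$, while $\tilde u_n\ge cz^2ne^n$. So $R_n$ is bounded on $(n_0/2,n_0]$. By (13) and (14), it is bounded on $[BN,n_1]$.

Now take $n_0=\lceil\sqrt{dN}\,\rceil$, so that $\varepsilon\to0$ and $d/n_0\to\infty$. The function $h(n)=\mathbb E_nR_{Z_\tau}$ is bounded, and $R_n=h(n)+o(1)$ uniformly on $[n_0,n_1]$. It remains to prove $h(d)-h(n_1)\to0$.

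### 6.5 The chain forgets its starting point

**Claim.** *For each integer $b\ge n_0$ there is a probability measure $\pi_b$ with the following property. From any starting point $n\ge2b$, the law of the first position at most $b$ dominates $c\,\pi_b$, where $c>0$ is absolute.*

A jump at most halves the position. By the Markov property we may therefore assume $2b\le n\le4b$. Put $w=\lceil\kappa(bz)^4\rceil$. Then $w=o(b)$, and $\kappa^4\asymp w$ on $[b,4b]$.

By Lemma 7(b), each jump has length at least $w$ with probability at least $c/\sqrt w$. So the expected number of visits to any $w$ consecutive sites in $(b,4b]$ is $O(\sqrt w)$. By Lemma 7(a), the expected overshoot when the chain first crosses any given level in $[b,2b]$ is at most
$$\sum_{j\ge0}C\sqrt w\sum_{k>jw}k^{-1/2}e^{-ck/w}\le C_1w .$$

Fix an integer $A\ge4C_1$ and let $I=(b,b+Aw]$. The chain visits $I$ with probability at least $\frac34$. The jumps made from $I$ have expected total length at least $Aw-C_1w$, and each has conditional mean $O(\sqrt w)$. So the expected number of visits to $I$ is at least $c\sqrt w$. There are now two cases.

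* Suppose $bz<1$. By Lemma 7(b), the chain jumps from any site of $I$ to any site of $(b-w,b]$ with probability at least $cw^{-3/2}$. Each site of $(b-w,b]$ is therefore the first position at most $b$ with probability at least $c/w$. Take $\pi_b$ uniform on these sites.
* Suppose $bz\ge1$. Then $w=1$, and from $I$ the chain reaches $b$ by unit steps with probability at least $c^A$. Take $\pi_b$ to be the point mass at $b$.

This proves the claim.

It follows that the oscillation of $h$ on $(2b,n_1]$ is at most $1-c$ times its oscillation on $(b/2,n_1]$. Apply this with $b=n_0,4n_0,4^2n_0,\dots$, as long as $2b<d$. The number of applications tends to infinity and $h$ is bounded, so $h(d)-h(n_1)\to0$. Hence $R_d\to1$. This proves Proposition 6 and Theorem 3. ∎
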